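\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem*{Rmk}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\Gt}{\overline{G}}
\newcommand{\Tt}{\overline{T}}
\newcommand{\It}{\overline{I}}
\newcommand{\Kt}{\overline{K}}
\newcommand{\Bt}{\overline{B}}
\newcommand{\Gammat}{\overline{\Gamma}}
\newcommand{\Yt}{Y_{Q,n}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
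\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Iwahori types for wild covers]{Iwahori types and Shimura correspondences for wild covers of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gt$ be an $n$-fold Brylinski-Deligne cover of a split connected reductive $p$-adic group, with no condition on $p$, $n$ or the root system. Karasiewicz and Takeda constructed a representation $\sigma$ of an Iwahori subgroup $\It$ of $\Gt$, conjectured three properties of it, and established them for certain simply-laced double covers. We settle these conjectures in general.

1) The pair $(\It,\sigma)$ is a type. The same construction gives a type for every genuine principal series block.

2) Its Hecke algebra is the Iwahori-Hecke algebra of the linear group with the same dual group as $\Gt$. This gives a local Shimura correspondence that matches principal series.

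3) The representation $\sigma$ extends to the hyperspecial subgroup $\Kt$. We compute its dimension, its depth, and the least depth of a genuine representation of $\Kt$. The two depths agree, except for an explicit family in which the residue field is $\mathbb{F}_2$ and $\SL_2$ is a direct factor. There the conjectured minimality is false.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations and objectives}
A global $n$-fold cover of a reductive group is wild at the places dividing $n$. At such a place the cover usually does not split over a hyperspecial subgroup, so there are no genuine spherical vectors in the usual sense. Karasiewicz and Takeda \cite{KT25} proposed a substitute and listed the properties that it should have. Our objective is to decide these properties for every Brylinski-Deligne (BD) cover of a split group.

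\subsection{Pseudo-spherical representations}
Let $G\supseteq B=TU$ be a split connected reductive group over a $p$-adic field $F$, with a Borel subgroup. Let $\Phi\supseteq\Delta$ be the roots and simple roots, $W$ the Weyl group and $Y$ the cocharacter lattice. Let $T_0\subseteq I\subseteq K$ be the maximal compact subgroup of $T$ and the standard Iwahori and hyperspecial subgroups. Let $\Gamma(k)\subseteq K$ be the principal congruence subgroups.

Let $\Gt$ be an $n$-fold BD cover with quadratic form $Q$ and bilinear form $B_Q$. A bar denotes the preimage in $\Gt$. Put
\[
n_\alpha=\frac{n}{\gcd(n,Q(\alpha^\vee))},\qquad \Yt=\{y\in Y: B_Q(y,Y)\subseteq n\Z\}.
\]
Let $G'$ be the split group with cocharacter lattice $\Yt$, coroots $n_\alpha\alpha^\vee$ and roots $\alpha/n_\alpha$. It has the same dual group as $\Gt$. Let $I'\subseteq K'$ and $B'$ be its standard subgroups.

Dat's parahoric induction turns an irreducible genuine representation $\tau$ of $\Tt_0$ into an irreducible representation $\sigma$ of $\It$. Let $\Hcal=\Hcal(\Gt,\It;\sigma^\vee)$ be its Hecke algebra. When $\tau$ is distinguished pseudo-spherical, and under two hypotheses (H1), (H2) on the BD datum, the following are conjectured in \cite[\S1.3]{KT25}.
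\begin{itemize}
\item[P1)] $(\It,\sigma)$ is a type for the principal series block attached to $\tau$.
\item[P2)] $\Hcal$ is isomorphic to $\Hcal(G',I')$.
\item[P3)] $\sigma$ extends to $\Kt$, and the extension has minimal depth among genuine representations of $\Kt$.
\end{itemize}

For tame covers these are known by Savin \cite{S04} and Gan-Gao \cite{GG18}, and Wang \cite{Wa} treats tame principal series blocks. The wild results that we know concern double covers \cite{LS,S12,Wo,TW,Ka,KT25}. In \cite{KT25}, P1) and P3) are proved for the double covers of almost simple, simply connected, simply-laced groups of rank at least $2$. P2) is proved there in types $A_r,D_{2r+1},E_6,E_7$ and left open in types $D_{2r}$ and $E_8$. Covers of tori are treated in \cite{KT26}.

We use a weaker condition on $\tau$. Let $R_\alpha$ be the group of units $u$ such that $F(u^{1/n_\alpha})/F$ is unramified, and let $h_\alpha(u)\in\Tt$ be the Steinberg lift of $\alpha^\vee(u)$.

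\begin{Def}
The representation $\tau$ is \emph{$\Phi$-spherical} if $\tau(h_\alpha(u))=1$ for all $\alpha\in\Delta$ and $u\in R_\alpha$.
\end{Def}

Every $\tau$ considered in P1)--P3) is $\Phi$-spherical (Proposition \ref{P:sph}).

\subsection{Main results}
The first theorem contains P1).

\begin{Thm}[Theorems \ref{T:Hecke}, \ref{T:type}]
For every irreducible genuine representation $\tau$ of $\Tt_0$, the pair $(\It,\sigma)$ is a type for the principal series block attached to $\tau$. The algebra $\Hcal$ is an Iwahori-Hecke algebra of an affine reflection group, with all parameters equal to $q$, extended by a twisted group algebra.
\end{Thm}

The second contains P2).

\begin{Thm}[Theorem \ref{T:Shimura}]
If $\tau$ is $\Phi$-spherical, then $\Hcal\cong\Hcal(G',I')$. The block of $\tau$ is thus equivalent to the Iwahori block of $G'$, and the equivalence matches principal series.
\end{Thm}

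The third proves the first half of P3), and shows that our hypothesis cannot be weakened.

\begin{Thm}[Theorem \ref{T:ext}]\label{T:introK}
The representation $\sigma$ extends to $\Kt$ if and only if $\tau$ is $\Phi$-spherical. In that case the extension is unique, it is irreducible on $\Gammat(1)$, and
\[
\dim\sigma=\big|[Y:\Yt]\big|_F^{-1/2}\prod_{\alpha>0}|n_\alpha|_F^{-1}.
\]
\end{Thm}

A finite Shimura correspondence and a Satake isomorphism follow (Corollary \ref{C:finite}).

The \emph{depth} of an irreducible representation of $\Kt$ is the least $k\geq1$ such that $\Gammat(k)$ acts by scalars. For $m\mid n$ put
\[
c(m)=1\ \text{ if }p\nmid m,\qquad c(m)=v(m)+\frac{v(p)}{p-1}\ \text{ if }p\mid m.
\]
Let $m_0$ be the exponent of $Y/\Yt$. Call a root $\alpha$ \emph{exceptional} if $q=2$, $n_\alpha$ is even, and $\alpha$ is a root of a direct factor $\SL_2$ of $G$. Let $c$ be the largest of $c(m_0)$ and the $c(n_\alpha)$. Define $c^\flat$ in the same way, with $c(n_\alpha)-1$ in place of $c(n_\alpha)$ for exceptional $\alpha$.

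\begin{Thm}\label{T:depth}
Let $\tau$ be $\Phi$-spherical. Then $\sigma$ has depth $c$, and the least depth of an irreducible genuine representation of $\Kt$ is $c^\flat$. In particular $\sigma$ has minimal depth if there is no exceptional root, and it does not have minimal depth for the double cover of $\SL_2(\Q_2(i))$.
\end{Thm}

\begin{Rmk}
In \cite{KT25} depth is measured by asking that $\Gammat(k)$ act through $\mu_n$. For simply connected $G$, the proof shows that $\sigma$ has depth $c$ in that sense too. So it is minimal in that sense if there is no exceptional root. The counterexample over $\Q_2(i)$ also holds in both senses. For general $G$ one has to allow scalars, because of twists by characters of $K$. This is already visible for the trivial double cover of $\mathrm{GL}_1(\Q_2)$ and the character of conductor $4$.
\end{Rmk}

We do not determine the twisting cocycle in $\Hcal$ when $\tau$ is not $\Phi$-spherical.

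Our method is to induce $\tau$ to the Iwahori subgroups of all alcoves at once, and to compare neighbouring alcoves by a calculation in rank one. This calculation involves a Gauss sum that generalizes the square roots in \cite[\S4.5]{KT25}. It gives the quadratic relation up to one unknown constant, which is then forced by an integrality argument.

Several ingredients come from elsewhere. Parahoric induction, and its comparison with Jacquet modules for linear groups, are due to Dat \cite{D09}; see also \cite{Cr,CMO}. The integrality argument is modelled on Howlett-Lehrer \cite{HL}. The passage from single walls to a Coxeter presentation follows Morris \cite{Mo} and Roche \cite{Ro}.

In \S\ref{S:prelim}--\ref{S:para} we treat the torus and parahoric induction. In \S\ref{S:Hecke} we compute $\Hcal$. In \S\ref{S:types} we prove the type theorem and the Shimura correspondence, and in \S\ref{S:K} we study $\Kt$. The appendix concerns the Hilbert symbol.

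\medskip
\begin{center}{\bf Notation and assumptions}\end{center}

The field $F$ is finite over $\Q_p$ and contains the group $\mu_n$ of all $n$-th roots of unity. We write $\Ocal$, $\pf=\varpi\Ocal$, $\kappa$ and $q=\#\kappa$ as usual, with $v(\varpi)=1$ and $|\varpi|=q^{-1}$. We fix an embedding $\mu_n\subseteq\C^\times$. Representations of subgroups containing $\mu_n$ are smooth and genuine. Representations of compact groups carry invariant inner products.

For a compact group $H$, the averaging operator is $e_H$. The projector onto $\tau$-isotypic vectors is $e_\tau$. The Haar measure on $\Ocal^\times$ has mass $1$. We write $x\sim y$ for equality up to a nonzero scalar.

\section{Preliminaries}\label{S:prelim}

\subsection{Hilbert symbols}
For $m\mid n$ let $(-,-)_m$ be the $m$-th Hilbert symbol, and put $R_m=\{u\in\Ocal^\times:(u,\Ocal^\times)_m=1\}$. The following is proved in the appendix.

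\begin{Lem}\label{L:Hilb}\leavevmode
\begin{enumerate}
\item $R_m$ consists of the units $u$ with $F(u^{1/m})/F$ unramified. It contains $\mu_{q-1}$, equals $R_n\Ocal^{\times m}$, and has index $|m|^{-1}$ in $\Ocal^\times$. The map $u\mapsto(u,\varpi)_m$ identifies $R_m/\Ocal^{\times m}$ with $\mu_m$.
\item For $k\ge1$, we have $1+\pf^k\subseteq R_m$ if and only if $k\geq c(m)$. Also $1+\pf^{c(m)+1}\subseteq F^{\times m}$.
\item Let $q=2$, $F\neq\Q_2$, $m$ even and $k=c(m)-1$. Then $(1+\pf^2,1+\pf^k)_m=1$. For $0\ne s\in\Ocal$ and $t\in\pf^k$, the symbol $(s,1+st)_m$ is $-1$ if $v((s+s^2)t)=k+1$, and is $1$ otherwise.
\end{enumerate}
\end{Lem}

Put $(a,b)_\alpha=(a,b)_n^{Q(\alpha^\vee)}$. This is a power of $(a,b)_{n_\alpha}$ with exponent prime to $n_\alpha$, and $R_\alpha=R_{n_\alpha}$.

\subsection{Steinberg relations}
Unipotent subgroups of $G$ lift uniquely to $\Gt$, and we identify them with their lifts. Thus $x_\alpha(t)$ denotes an element of $\Gt$, as do
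\[
w_\alpha(t)=x_\alpha(t)x_{-\alpha}(-t^{-1})x_\alpha(t),\qquad h_\alpha(t)=w_\alpha(t)w_\alpha(-1).
\]
By \cite{BD01} (see \cite[\S\S2--3]{GG18}), $B_Q(\alpha^\vee,y)=Q(\alpha^\vee)\la\alpha,y\ra$ and
\begin{equation}\label{E:torus}
[\,\overline{y(a)},\overline{y'(b)}\,]=(a,b)_n^{B_Q(y,y')},\qquad h_\alpha(a)h_\alpha(b)=(a,b)_\alpha h_\alpha(ab).
\end{equation}
Suppose that $g$ normalizes $\Tt$ and conjugates $x_\alpha(t)$ to $x_\beta(bt)$. By uniqueness of lifts, it conjugates $w_\alpha(t)$ to $w_\beta(bt)$. In particular $w_\alpha(t)=w_{-\alpha}(-t^{-1})$. Also $w_\alpha(t)^{-1}=w_\alpha(-t)$.

For $s\neq0$ and $u=1+st\neq0$ these relations give
\[
x_\alpha(s)x_{-\alpha}(t)=x_{-\alpha}(1/s)w_\alpha(s)x_{-\alpha}(u/s)=x_{-\alpha}(t/u)w_\alpha(s)w_\alpha(s/u)^{-1}x_\alpha(s/u).
\]
By \eqref{E:torus}, therefore,
\begin{equation}\label{E:swap}
x_\alpha(s)x_{-\alpha}(t)=(-s,u)_\alpha\,x_{-\alpha}(t/u)\,h_\alpha(u)\,x_\alpha(s/u).
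\end{equation}

\subsection{Affine Weyl group}
The group $W_{\rm ea}=N_G(T)/T_0=W\ltimes Y$ acts on $Y\otimes\mathbb R$, with $y(\varpi)$ acting as translation by $-y$. An affine root $a=\alpha+k$ has a reflection $s_a$ and a root group $U_a=x_\alpha(\pf^k)$. We put $e_a=e_{U_a}$.

For an alcove $C$, the Iwahori subgroup $\It_C$ is generated by $\Tt_0$ and the $U_a$ with $a>0$ on $C$. Let $C_0$ be the alcove of $\It$. For a positive system $P\subseteq\Phi$, let $U_{C,P}$ be generated by those $U_a\subseteq\It_C$ whose gradient lies in $P$.

\section{Pseudo-spherical representations of $\Tt_0$}

From now on $\tau$ is an irreducible genuine representation of $\Tt_0$. Let $W_\tau$ be its stabilizer in $W_{\rm ea}$, and put $T_k=Y\otimes(1+\pf^k)$. The first lemma is essentially contained in \cite{KT26}.

\begin{Lem}\label{L:torus}
The stabilizer of $\tau$ in $\Tt$ is $Z(\Tt)\Tt_0$, and $W_\tau\cap Y=\Yt$. The representation $\tau$ is irreducible on $\Tt_1$ and has dimension $|[Y:\Yt]|^{-1/2}$. For $k\geq1$, the group $\Tt_k$ is central in $\Tt_0$ if and only if $k\geq c(m_0)$.
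\end{Lem}

\begin{proof}
If $y\in\Yt$, the lifts of $y(\varpi)$ are central in $\Tt$. Otherwise they fail to commute with the lifts of some $y'(u)$ with $u\in R_n$. The latter are central in $\Tt_0$, so $y(\varpi)$ changes the central character of $\tau$.

Choose bases $(y_i)$ and $(y_i')$ of $Y$ with $B_Q(y_i,y_j')=b_i\delta_{ij}$, and put $m_i=n/\gcd(n,b_i)$. Then $Y/\Yt\cong\bigoplus\Z/m_i$. A lift of $\prod y_i(u_i)$ is central in $\Tt_0$ if and only if $u_i\in R_{m_i}$ for all $i$. The remaining claims follow from Lemma \ref{L:Hilb} and $(\dim\tau)^2=[\Tt_0:Z(\Tt_0)]$.
\end{proof}

So the irreducible representations of $\Tt$ containing $\tau$ are the
\[
\tau_\chi=\Ind_{Z(\Tt)\Tt_0}^{\Tt}\chi\tau,
\]
where $\chi$ is a character of $Z(\Tt)$ agreeing with $\tau$ on $Z(\Tt)\cap\Tt_0$. They form a single class under unramified twists.

\subsection{Gauss sums}
For $a=\alpha+k$ and $u\in\Ocal^\times$ put
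\[
w_a(u)=w_\alpha(\varpi^ku),\qquad h_a(u)=w_a(u)w_a(1)^{-1}=(u,\varpi)_\alpha^{-k}h_\alpha(u).
\]
Then
\begin{equation}\label{E:ha}
w_a(uu')w_a(u')^{-1}=(u,u')_\alpha^{-1}h_a(u).
\end{equation}
On $R_\alpha$, the map $h_a$ is a homomorphism into $Z(\Tt_0)$. Define
\[
\Sigma_\tau=\{a:\tau(h_a(R_\alpha))=1\},\qquad \Gcal_a=\int_{\Ocal^\times}w_a(u)\,du.
\]
The operator $\Gcal_a$ acts on every smooth representation of $\la\Tt_0,w_a(1)\ra$.

\begin{Lem}\label{L:Gauss}
The operator $\Gcal_a$ commutes with $\Tt_0$. If $a\notin\Sigma_\tau$, then $\Gcal_ae_\tau=0$. If $a\in\Sigma_\tau$, then $\Gcal_a^2e_\tau=|n_\alpha|e_\tau$ and $s_a\in W_\tau$. The set $\Sigma_\tau$ is stable under $W_\tau$; in particular $\Sigma_\tau=-\Sigma_\tau$.
\end{Lem}

\begin{proof}
An element $t\in\Tt_0$ conjugates $w_a(u)$ to $w_a(\alpha(t)u)$, which gives the first claim. By \eqref{E:ha}, $h_a(u)\Gcal_a=\Gcal_a$ for $u\in R_\alpha$, which gives the second. Since $w_a(u)^{-1}=w_a(-u)$,
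\[
\Gcal_a^2=\iint(u,u')_\alpha^{-1}h_a(u)\,du'\,du=\int_{R_\alpha}h_a(u)\,du,
\]
and $R_\alpha$ has measure $|n_\alpha|$. So for $a\in\Sigma_\tau$ the operator $\Gcal_a$ is invertible on $\tau$-isotypic vectors. It also carries them to ${}^{s_a}\tau$-isotypic vectors. Applying this to the representation induced from $\tau$ gives $s_a\in W_\tau$.

Finally, by \eqref{E:ha}, a lift of $w\in W_{\rm ea}$ conjugates $h_a(u)$ to $h_{wa}(u)$ for $u\in R_\alpha$.
\end{proof}

\begin{Prop}\label{P:sph}
If $\tau$ is $\Phi$-spherical, then $W_\tau=W\ltimes\Yt$ and $\Sigma_\tau=\{\alpha+k:\alpha\in\Phi,\ n_\alpha\mid k\}$. Under the hypothesis {\rm(H2)} of \cite{KT25}, every distinguished pseudo-spherical representation is $\Phi$-spherical.
\end{Prop}

\begin{proof}
We have $\Delta\subseteq\Sigma_\tau$, so $W\subseteq W_\tau$ and $\Phi\subseteq\Sigma_\tau$. The first claim now follows from Lemmas \ref{L:torus} and \ref{L:Hilb}(1).

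Let $\alpha\in\Delta$. A distinguished representation is trivial on $h_\alpha(\Ocal^{\times n_\alpha})$. A pseudo-spherical one is trivial on $\mathbf s(\alpha^\vee(R_n))$, where $\mathbf s$ is the section attached to the BD datum $(D,\eta)$. Moreover $h_\alpha(u)=(\eta(\alpha^\vee),u)_n\,\mathbf s(\alpha^\vee(u))$; see \cite[\S2]{KT26}. Hypothesis (H2) says that $\eta$ takes values in $\Ocal^\times F^{\times n}$, so this symbol is trivial for $u\in R_n$. We conclude since $R_\alpha=R_n\Ocal^{\times n_\alpha}$.
\end{proof}

\begin{Rmk}
A $\Phi$-spherical $\tau$ exists exactly when the group generated by the $h_\alpha(R_\alpha)$, $\alpha\in\Delta$, meets $\mu_n$ trivially. This is automatic if the derived group of $G$ is simply connected.
\end{Rmk}

\section{Parahoric induction}\label{S:para}

Let $J$ be one of the following groups: $\It_C\cap\It_D$ for alcoves $C,D$; the preimage $\Gammat_0(k)\subseteq\Kt$ of $B(\Ocal/\pf^k)$; or the intersection of one of these with a Levi subgroup containing $\Tt$. Put $J_\alpha=J\cap x_\alpha(F)$ and $J^\alpha=J_\alpha\Tt_0J_{-\alpha}$.

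For every positive system $P$ there is an Iwahori decomposition $J=J_P\Tt_0J_{-P}$, and $J_P=\prod_{\alpha\in P}J_\alpha$ in any order \cite[\S6.4]{BT}. Correspondingly $e_{J_P}=\prod e_{J_\alpha}$ in any order. The next lemma is known \cite{D09,Cr,CMO}, and we include the short proof.

\begin{Lem}\label{L:Dat}
Put $J^\pm=J_{\pm P}$. There is a unique irreducible representation $\sigma_J$ of $J$ on which $e_{J^+}e_{J^-}e_\tau\neq0$. The spaces $\sigma_J^{J^\pm}$ are isomorphic to $\tau$, and $\sigma_J^{J^+}$ generates $\sigma_J$ under $J^-$. On $\sigma_J^{J^+}$ the operator $e_{J^+}e_{J^-}$ is the scalar
\[
z_J=\dim\tau/\dim\sigma_J,
\]
and $z_J\in p^{\Z}$.
\end{Lem}

\begin{proof}
The $J^+$-invariants of $\Ind_{\Tt_0J^-}^J\tau$ form one copy of $\tau$. So exactly one irreducible $\sigma_J$ has both $\tau\subseteq\sigma_J^{J^-}$ and $\sigma_J^{J^+}\neq0$, and for it $\sigma_J^{J^+}\cong\tau$. This gives uniqueness. The copy of $\tau$ in $\sigma_J^{J^-}$ generates $\sigma_J$ under $J^+$, so $e_{J^+}$ does not kill it. Taking adjoints shows that $J^+$ and $J^-$ play symmetric roles.

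By Schur's lemma, $e_{J^+}e_{J^-}$ is a scalar $z_J$ on $\sigma_J^{J^+}$. The squared Hilbert-Schmidt norm of $e_{J^+}\sigma_J(g)e_{J^-}$ equals $z_J\dim\tau$ for every $g\in J$. By Schur orthogonality its average is $(\dim\tau)^2/\dim\sigma_J$.

Put $J_1=J^+\Tt_1J^-$. A $J_1$-endomorphism of $\sigma_J$ is determined by its restriction to $\sigma_J^{J^+}$, which is a scalar by Lemma \ref{L:torus}. So $\sigma_J$ is an irreducible projective representation of the pro-$p$ group $J_1/\mu_n$. Its dimension is thus a power of $p$, and so is $\dim\tau$.
\end{proof}

Thus $\sigma_J$ is the parahoric induction of $\tau$. If $J'\subseteq J$ is another such group, then $\sigma_J$ contains $\sigma_{J'}$, because $e_{J^+}e_{J^-}=e_{J^+}e_{J'^+}e_{J'^-}e_{J^-}$.

\begin{Lem}\label{L:prod}
The representation $\sigma_J$ does not depend on $P$, and $z_J=\prod_{\alpha\in P}z_{J^\alpha}$. If $\alpha$ is simple in $P$ and $P'=s_\alpha P$, then $e_{J_{-\alpha}}$ maps $\sigma_J^{J_P}$ bijectively onto $\sigma_J^{J_{P'}}$, and $e_{J_\alpha}e_{J_{-\alpha}}=z_{J^\alpha}$ on $\sigma_J^{J_P}$.
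\end{Lem}

\begin{proof}
Let $N^\pm$ be the product of the $J_{\pm\beta}$ with $\beta\in P\smallsetminus\{\alpha\}$. The group $J^\alpha$ normalizes $N^\pm$, and
\[
e_{J_P}e_{J_{-P}}=e_{J_\alpha}e_{J_{-\alpha}}e_{N^+}e_{N^-},\qquad
e_{J_{P'}}e_{J_{-P'}}=e_{J_{-\alpha}}e_{J_\alpha}e_{N^+}e_{N^-}.
\]
The first identity shows that $e_{N^+}e_{N^-}\sigma_J$ contains a copy of $\sigma_{J^\alpha}$. The second then shows that $P'$ gives the same $\sigma_J$.

By dimension, the $J_\alpha$- and $J_{-\alpha}$-invariants of this copy are $\sigma_J^{J_P}$ and $\sigma_J^{J_{P'}}$. This proves the last sentence, and shows that $e_{J_{-\alpha}}$ multiplies norms on $\sigma_J^{J_P}$ by $z_{J^\alpha}^{1/2}$. Along a minimal gallery from $P$ to $-P$ these maps compose to $e_{J_{-P}}$, which multiplies norms by $z_J^{1/2}$.
\end{proof}

We write $\sigma_C$ for $\sigma_{\It_C}$, so that $\sigma=\sigma_{C_0}$. We write $z_a$ for the constant of the group $U_a\Tt_0U_{1-a}$.

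\section{Hecke algebras}\label{S:Hecke}

\subsection{Basic theory}
Give each $\It_C$ volume $1$. Let $\Hcal(C,D)$ be the space of compactly supported functions $\phi:\Gt\to\Hom(\sigma_D,\sigma_C)$ with $\phi(kgk')=\sigma_C(k)\phi(g)\sigma_D(k')$ for $k\in\It_C$ and $k'\in\It_D$. These spaces multiply by convolution, and $\Hcal=\Hcal(C_0,C_0)$.

For a representation $\pi$ of $\Gt$ put $M_C(\pi)=\Hom_{\It_C}(\sigma_C,\pi)$. The formula
\[
f\cdot\phi=\int_{\Gt}\pi(g^{-1})f\phi(g)\,dg
\]
identifies $\Hcal(C,D)$ with the natural transformations $M_C\to M_D$, by Frobenius reciprocity and Yoneda's lemma. By Lemma \ref{L:Dat},
\[
r_{C,P}(\pi):=e_{U_{C,P}}e_{U_{C,-P}}e_\tau\pi=M_C(\pi)\otimes\sigma_C^{U_{C,P}}.
\]
We let $\Hcal(C,C)$ act on $r_{C,P}(\pi)$ through the first factor.

\subsection{Support}

\begin{Lem}\label{L:theta}
Up to a scalar there is exactly one nonzero $\theta_{C,D}\in\Hcal(C,D)$ supported on $\It_C\It_D$. If $U_{C,P}\subseteq U_{D,P}$, then
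\[
e_{U_{D,P}}:r_{C,P}(\pi)\to r_{D,P}(\pi)
\]
is the tensor product of the action of $\theta_{C,D}$ with a $\Tt_0$-isomorphism that does not depend on $\pi$. If $\sigma_D$ is instead induced from some $\tau'\not\cong\tau$, there is no nonzero function with this support.
\end{Lem}

\begin{proof}
Such functions correspond to $A\in\Hom_J(\sigma_D,\sigma_C)$, where $J=\It_C\cap\It_D$. There is always a $P$ with $U_{C,P}\subseteq U_{D,P}$, and then $J=U_{C,P}\Tt_0U_{D,-P}$.

The map $A$ sends $\sigma_D^{U_{D,P}}$ into $\sigma_C^{U_{C,P}}$. It is determined by this restriction, since $U_{D,-P}\subseteq J$. This gives uniqueness and the last claim. A nonzero $A$ exists because $\sigma_C$ and $\sigma_D$ both contain $\sigma_J$.

Since $\It_D=JU_{D,P}$, the map $f\cdot\theta_{C,D}$ is a fixed positive multiple of $\int_{U_{D,P}}\pi(u^{-1})fA\sigma_D(u)\,du$. On $\sigma_D^{U_{D,P}}$ this integral is $e_{U_{D,P}}fA$.
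\end{proof}

A lift $\dot w$ of $w\in W_{\rm ea}$ conjugates $\sigma_D$ to the representation of $\It_{wD}$ induced from ${}^w\tau$, by Lemma \ref{L:prod}. For $w\in W_\tau$ we thus get invertible elements $\rho_w\in\Hcal(wD,D)$ supported on $\dot w\It_D$. They satisfy $\rho_w\rho_{w'}\sim\rho_{ww'}$ and $\rho_w\theta_{D,E}\sim\theta_{wD,wE}\rho_w$. Lemma \ref{L:theta} and the Iwahori-Bruhat decomposition give
\begin{equation}\label{E:support}
\Hcal=\bigoplus_{w\in W_\tau}\Hcal_w,\qquad \Hcal_w=\C\,\theta_{C_0,wC_0}\rho_w,
\end{equation}
where $\Hcal_w$ consists of the functions supported on $\It\dot w\It$.

\subsection{Quadratic relations}
Let $C,D$ be adjacent alcoves. Let $a=\alpha+k$ vanish on their common wall and be positive on $C$. Choose $P$ in which $\alpha$ is simple, and put $P'=s_\alpha P$.

\begin{Prop}\label{P:rank1}
The element $\theta_{C,D}$ is invertible, and the following hold on $r_{C,P}(\pi)$.
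\begin{enumerate}
\item If $a\notin\Sigma_\tau$, then $e_ae_{-a}=q^{-1}z_a$, and $\theta_{C,D}\theta_{D,C}\sim1$.
\item If $a\in\Sigma_\tau$, then $z_a=|n_\alpha|$. There is $T_a\in\Hcal(C,C)$, supported on $\It_C\dot s_a\It_C$, such that
\[
T_a^2=(q-1)T_a+q,\qquad e_a\Gcal_a=q^{-1}|n_\alpha|T_a,\qquad e_ae_{-a}=q^{-2}|n_\alpha|T_a^2.
\]
\end{enumerate}
\end{Prop}

\begin{proof}
The groups $U_{C,P}$, $U_{C,P'}$, $U_{D,P'}$, $U_{D,P}$ are $NU_a$, $NU_{1-a}$, $NU_{-a}$, $NU_{a+1}$, for a single group $N$ normalized by $U_{\pm a}$. Consider
\begin{equation}\label{E:square}
r_{C,P}\xrightarrow{\ e_{1-a}\ }r_{C,P'}\xrightarrow{\ e_{-a}\ }r_{D,P'}\xrightarrow{\ e_{a+1}\ }r_{D,P}\xrightarrow{\ e_a\ }r_{C,P}.
\end{equation}
By Lemma \ref{L:prod}, the first and third maps are isomorphisms that act only on the second tensor factor. By Lemma \ref{L:theta}, the other two are given by $\theta_{C,D}$ and $\theta_{D,C}$. The composite is $e_ae_{-a}$. So $e_ae_{-a}$ is the action of an element $L\sim\theta_{C,D}\theta_{D,C}$ of $\Hcal(C,C)$.

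The elements of $U_{-a}\smallsetminus U_{1-a}$ are the $x_{-\alpha}(-t^{-1})=x_\alpha(-t)w_\alpha(t)x_\alpha(-t)$ with $t\in\varpi^k\Ocal^\times$. Also $e_ae_{1-a}=z_a$ on $r_{C,P}(\pi)$, by Lemma \ref{L:prod}. Hence on this space
\begin{equation}\label{E:key}
L=q^{-1}z_a+(1-q^{-1})X,\qquad\text{where }X=e_a\Gcal_ae_a.
\end{equation}
If $a\notin\Sigma_\tau$, then $X=0$ there by Lemma \ref{L:Gauss}, and (1) follows.

Let $a\in\Sigma_\tau$. By \eqref{E:key}, $X$ preserves $r_{C,P}(\pi)$, and $q|n_\alpha|^{-1}X$ is the action of an element $T_a\in\C+\C L$. Since $\Gcal_ae_a=e_{-a}\Gcal_a$, Lemma \ref{L:Gauss} gives
\[
X^2=e_ae_{-a}\Gcal_a^2e_a=|n_\alpha|L.
\]
Together with \eqref{E:key}, this gives
\begin{equation}\label{E:quad}
T_a^2=(q-1)T_a+qz_a|n_\alpha|^{-1}.
\end{equation}
So $T_a$ and $L$ are invertible. In both cases the same holds with $C$ and $D$ exchanged, so $\theta_{C,D}$ is invertible.

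The element $T_a$ is supported in the parahoric subgroup $\Kt_a=\It_C\cup\It_C\dot s_a\It_C$. Take $\pi=\ind_{\It_C}^{\Gt}\sigma_C$, with its canonical $f_0\in M_C(\pi)$. For $x\in\sigma_C^{U_{C,P}}$, the vector $(f_0\cdot T_a)(x)$ is the function $g\mapsto T_a(g)x$. It is also a multiple of $Xf_0(x)$, which is supported on $\It_C\dot s_a\It_C$. As $T_a(1)$ is a scalar, $T_a(1)=0$.

It remains to find $z_a$. Let $\lambda_+>0>\lambda_-$ be the roots of \eqref{E:quad}. Since $T_a(1)=0$, the endomorphism $T_a$ of $\Ind_{\It_C}^{\Kt_a}\sigma_C$ has trace $0$. Hence $\lambda_+/\lambda_-$ is rational. As $\lambda_++\lambda_-=q-1$, both roots are rational.

By Lemma \ref{L:Dat}, $\lambda_+\lambda_-\in-p^{\Z}$. So the roots are units of $\Z[1/p]$, say $\lambda_+=p^i$ and $\lambda_-=-p^j$ with $i>j$. Then $p^j(p^{i-j}-1)=q-1$ forces $j=0$ and $p^i=q$. Thus $z_a=|n_\alpha|$.
\end{proof}

\subsection{Braid relations}
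A \emph{$\tau$-wall} is the zero set of an element of $\Sigma_\tau$.

\begin{Lem}\label{L:gallery}
Every $\theta_{C,D}$ is invertible. If no $\tau$-wall separates $D$ from both $C$ and $E$, then $\theta_{C,D}\theta_{D,E}\sim\theta_{C,E}$.
\end{Lem}

\begin{proof}
If no wall at all separates $D$ from both $C$ and $E$, then $\It_C\It_D\It_E=\It_C\It_E$. So $\theta_{C,D}\theta_{D,E}\in\C\theta_{C,E}$. By Proposition \ref{P:rank1} and induction, each $\theta_{C,E}$ is therefore invertible, and is proportional to the product along any minimal gallery.

For the second claim, follow a minimal gallery from $D$ to $E$. This reduces us to $D$ and $E$ adjacent, with their wall separating $C$ from $D$. It is then not a $\tau$-wall, and
\[
\theta_{C,D}\theta_{D,E}\sim\theta_{C,E}\theta_{E,D}\theta_{D,E}\sim\theta_{C,E}
\]
by Proposition \ref{P:rank1}(1).
\end{proof}

Let $W_\tau^0$ be generated by the $s_a$ with $a\in\Sigma_\tau$. Let $\mathfrak C\supseteq C_0$ be a chamber for the $\tau$-walls, $S_\tau$ the set of reflections in its walls, and $\Omega_\tau$ its stabilizer in $W_\tau$. By Lemma \ref{L:Gauss} and \cite[V, \S3]{Bou}, $(W_\tau^0,S_\tau)$ is a Coxeter system and $W_\tau=W_\tau^0\rtimes\Omega_\tau$. The length $\ell(w)$ is the number of $\tau$-walls separating $C_0$ from $wC_0$.

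\begin{Thm}\label{T:Hecke}
If $\ell(ww')=\ell(w)+\ell(w')$, then $\Hcal_w\Hcal_{w'}=\Hcal_{ww'}$. For $s\in S_\tau$ there is a unique $T_s\in\Hcal_s$ with $T_s^2=(q-1)T_s+q$. These elements satisfy the braid relations, and
\[
\Hcal\cong\Hcal(W_\tau^0,q)\rtimes\C[\Omega_\tau,\natural]
\]
for some $2$-cocycle $\natural$ on $\Omega_\tau$, where $\omega\in\Omega_\tau$ acts by $T_s\mapsto T_{\omega s\omega^{-1}}$.
\end{Thm}

\begin{proof}
The first claim follows from \eqref{E:support} and Lemma \ref{L:gallery}.

Let $s=s_a\in S_\tau$. Choose an alcove $D\subseteq\mathfrak C$ having $a$ as a wall, and take $T_a\sim\theta_{D,sD}\rho_s$ from Proposition \ref{P:rank1}. Then
\[
T_s:=\theta_{C_0,D}T_a\theta_{C_0,D}^{-1}\sim\theta_{C_0,D}\theta_{D,sD}\theta_{sD,sC_0}\rho_s\sim\theta_{C_0,sC_0}\rho_s.
\]
So $T_s\in\Hcal_s$, and it satisfies the quadratic relation. No other multiple of $T_s$ does, because $q\neq1$.

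Suppose that $sw=ws'$ has length $\ell(w)+1$, with $s'\in S_\tau$. For $0\neq\phi\in\Hcal_w$, the element $\phi^{-1}T_s\phi$ lies in $\Hcal_{s'}$ and satisfies the quadratic relation. So it equals $T_{s'}$. This gives both the braid relations and the action of $\Omega_\tau$. The isomorphism follows from \eqref{E:support}.
\end{proof}

\section{Iwahori types}\label{S:types}

\subsection{The type theorem}
We use Bernstein's theory of cuspidal support and blocks, which holds for finite central extensions \cite{Be,FP}.

\begin{Thm}\label{T:type}
For every smooth representation $\pi$ and every alcove $C$, the projection $r_{C,\Phi^+}(\pi)\to e_\tau\pi_U$ is bijective. Hence $\Hom_{\It}(\sigma,\pi)\cong\Hom_{\Tt_0}(\tau,\pi_U)$ naturally in $\pi$. The pair $(\It,\sigma)$ is a type for $[\Tt,\tau_\chi]_{\Gt}$, and $M_{C_0}$ is an equivalence from this block to the category of right $\Hcal$-modules.
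\end{Thm}

\begin{proof}
Move an alcove $D$ from $C$ to infinity in a strictly dominant direction. Then $U_{D,\Phi^+}$ exhausts $U$, and $U_{D,\Phi^-}$ shrinks to $1$. By Lemmas \ref{L:theta} and \ref{L:gallery}, the maps
\[
e_{U_{D,\Phi^+}}:r_{C,\Phi^+}(\pi)\to r_{D,\Phi^+}(\pi)
\]
are bijective. They commute with projection to $\pi_U$.

A vector that dies in $\pi_U$ is killed by $e_{U_{D,\Phi^+}}$ for distant $D$. This gives injectivity. A vector $x\in e_\tau\pi$ is fixed by $U_{D,\Phi^-}$ for distant $D$, and then $e_{U_{D,\Phi^+}}x\in r_{D,\Phi^+}(\pi)$. This gives surjectivity.

Let $\pi$ be irreducible. If it contains $\sigma$, then $\pi_U$ contains $\tau$. The isotypic components of the $\Tt$-conjugates of $\tau$ form a direct summand of $\pi_U$, so some $\tau_\chi$ is a quotient of $\pi_U$. Thus $\pi$ lies in the block.

Conversely, if $\pi$ lies in the block, then $\pi_U$ contains ${}^w\tau$ for some $w\in W$. The first claim, applied to ${}^w\tau$, shows that $\pi$ contains ${}^{\dot w}\sigma_{w^{-1}C_0}$. So $M_{w^{-1}C_0}(\pi)\neq0$, and $M_{C_0}(\pi)\ne0$ by Lemma \ref{L:gallery}.

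The finitely generated projective representation $\ind_{\It}^{\Gt}\sigma$ thus has as its irreducible quotients exactly the irreducible objects of the block. It is therefore a progenerator of the block, as in \cite[\S4]{BK}.
\end{proof}

Let $\delta$ be the modulus character of $B$. For $t\in Z(\Tt)$, define $\Theta_t\in\Hcal$ by letting it act on $\Hom_{\Tt_0}(\tau,\pi_U)$ as $\delta^{1/2}(t)\pi_U(t^{-1})$. The $\Theta_t$ commute with each other.

Let $y_t\in\Yt$ be the translation defined by $t$. If $y_t$ is dominant, then $\theta_{C_0,tC_0}\rho_t$ acts as a nonzero multiple of $\pi_U(t^{-1})$, by Lemma \ref{L:theta}. Hence
\begin{equation}\label{E:dom}
\Theta_t\in\Hcal_{y_t}\quad\text{when $y_t$ is dominant.}
\end{equation}

\subsection{Shimura correspondence}
Now let $\tau$ be $\Phi$-spherical. By Proposition \ref{P:sph}, $(W_\tau,S_\tau)$ is the extended affine Weyl group of $G'$ with its standard generators. In particular $\Omega_\tau\cong\Yt/\sum\Z n_\alpha\alpha^\vee$. The next lemma is needed only to match principal series.

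\begin{Lem}\label{L:exponent}
Suppose that $M_{C_0}(\pi)$ is a line on which every $T_s$ acts by $q$. Let $\alpha\in\Delta$ and $t=h_\alpha(\varpi^{n_\alpha})$. Then $\Theta_t$ acts on this line by $q^{-1}$.
\end{Lem}

\begin{proof}
Each $T_a$ of Proposition \ref{P:rank1} is conjugate to some $T_s$ by elements $\rho$ and $\theta$. So it acts by $q$ on the line $M_C(\pi)$.

Put $P=\Phi^+$ and $P'=s_\alpha P$, and let $U'$ be the unipotent group of $P'$. Define $b_C:e_\tau\pi_U\to e_\tau\pi_{U'}$ by lifting to $r_{C,P}(\pi)$ and projecting to $\pi_{U'}$. It is bijective, by Lemma \ref{L:prod} and Theorem \ref{T:type} for $P'$.

Let $C,D$ be adjacent. If their wall has gradient different from $\pm\alpha$, then $r_{C,P}$ and $r_{D,P}$ are identified by averaging over a subgroup of $U\cap U'$. So $b_D=b_C$.

Suppose instead that their wall is $a=\alpha+k$, positive on $C$. By \eqref{E:square}, $e_ae_{-a}$ on $r_{C,P}$ and $e_{-a}e_a$ on $r_{D,P'}$ are the same scalar $\lambda$. Let $x\in r_{C,P}$. The vector $e_{a+1}e_{-a}x\in r_{D,P}$ has the class of $\lambda x$ in $\pi_U$, and the class of $z_{-a}x$ in $\pi_{U'}$. So $\lambda b_D=z_{-a}b_C$. Proposition \ref{P:rank1}, applied to $D$ and $-a$, now gives
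\[
b_D=b_C\ \text{ if }a\in\Sigma_\tau,\qquad b_D=qb_C\ \text{ otherwise.}
\]

If $a\in\Sigma_\tau$, then $\Gcal_ax\in r_{D,P'}$ and $e_a\Gcal_ax=|n_\alpha|x=e_ae_{-a}x$. Since $e_a$ is injective on $r_{D,P'}$, we get $\Gcal_ax=e_{-a}x$. So $b_C$ is the map induced by $\Gcal_a$.

Between the walls $\alpha$ and $\alpha+n_\alpha$ lie $n_\alpha-1$ parallel walls, none of them a $\tau$-wall. Hence $\Gcal_{\alpha+n_\alpha}=q^{n_\alpha-1}\Gcal_\alpha$ as maps $e_\tau\pi_U\to e_\tau\pi_{U'}$. On the other hand $\Gcal_{\alpha+n_\alpha}=\Gcal_\alpha t^{-1}$, by \eqref{E:torus}. So $t^{-1}$ acts on $e_\tau\pi_U$ by $q^{n_\alpha-1}$. Finally $\delta^{1/2}(t)=q^{-n_\alpha}$.
\end{proof}

Fix a unitary character $\chi$ of $Z(\Tt)$ that agrees with $\tau$ on $Z(\Tt)\cap\Tt_0$ and satisfies $\chi(h_\alpha(\varpi^{n_\alpha}))=1$ for $\alpha\in\Delta$. One exists because the simple coroots are linearly independent. In the setting of \cite{KT25} one may take the given distinguished character.

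\begin{Thm}\label{T:Shimura}
There is an isomorphism $\Hcal\cong\Hcal(G',I')$ that preserves supports, the involution $\phi^*(g)=\phi(g^{-1})^*$, and the trace $\phi\mapsto\phi(1)$. For every $\nu:Y\to\C^\times$, viewed as an unramified character, the resulting equivalence of blocks sends
\[
\Ind_{\Bt}^{\Gt}(\nu\otimes\tau_\chi)\quad\text{to}\quad\Ind_{B'}^{G'}(\nu|_{\Yt}),
\]
both inductions being normalized.
\end{Thm}

\begin{proof}
Sending each $T_s$ to $q$ defines a homomorphism $\Hcal\to\C[\Omega_\tau,\natural]$. Every class in $\Omega_\tau$ contains a dominant element of $\Yt$. So by \eqref{E:dom} the target is spanned by images of the $\Theta_t$, and it is therefore commutative. It follows that $\Hcal$ has a character $\xi$ with $\xi(T_s)=q$ for all $s$.

The element $\vartheta_y=\chi(t)\Theta_t$ depends only on $y=y_t$. Let $\rho'$ be half the sum of the positive roots of $G'$. By Lemma \ref{L:exponent}, the character $y\mapsto\xi(\vartheta_y)q^{-\la\rho',y\ra}$ is trivial on the coroots of $G'$, so it factors through $\Omega_\tau$. The algebra $\Hcal$ is graded by $\Omega_\tau$. After twisting $\xi$ we may thus assume that $\xi(\vartheta_y)=q^{\la\rho',y\ra}$ for all $y$.

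Define $T_w\in\Hcal_w$ by $\xi(T_w)=q^{\ell(w)}$. By Theorem \ref{T:Hecke}, $T_wT_{w'}=T_{ww'}$ whenever lengths add. Together with the quadratic relations, this is the Iwahori-Matsumoto presentation of $\Hcal(G',I')$ \cite{IM}. Supports and traces are preserved by construction.

By uniqueness, $T_s^*=T_s$. The map $\omega\mapsto T_\omega^*T_\omega$ is a character of $\Omega_\tau$ with positive values. If $y$ is orthogonal to all roots, then $T_y=\vartheta_y$, and this is unitary because $t$ is central in $\Gt$ and $\chi$ is unitary. Such $y$ form a subgroup of finite index in $\Omega_\tau$. So $T_\omega^*=T_\omega^{-1}$ for all $\omega$.

For dominant $y$, the element $\vartheta_y$ is the unique one in $\Hcal_y$ with $\xi(\vartheta_y)=q^{\la\rho',y\ra}$. The same description holds for $G'$, where $\xi$ comes from the trivial representation. So the isomorphism matches the $\vartheta_y$ for all $y$. By Theorem \ref{T:type} and Frobenius reciprocity, each of the two principal series corresponds to the module coinduced from the character $\vartheta_y\mapsto\nu(y)$.
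\end{proof}

\section{Pseudo-spherical representations of $\Kt$}\label{S:K}

\subsection{Extending $\sigma$}

\begin{Thm}\label{T:ext}
Theorem \ref{T:introK} holds.
\end{Thm}

\begin{proof}
Suppose that $\sigma$ extends to $\Kt$, and let $\alpha\in\Delta$. The function equal to $\sigma$ on $\It\dot s_\alpha\It$ and zero elsewhere satisfies $T^2=(q-1)T+q$. If $\alpha\notin\Sigma_\tau$, then $\ell(s_\alpha)=0$, and $T^2$ would be a scalar. So $\tau$ is $\Phi$-spherical.

Conversely, let $\tau$ be $\Phi$-spherical. Then
\[
\varepsilon=[K:I]^{-1}\sum_{w\in W}T_w
\]
is an idempotent supported on $\Kt$, since $[K:I]=\sum_{w\in W}q^{\ell(w)}$. Its trace on $\Ind_{\It}^{\Kt}\sigma$ is $[K:I]\,\varepsilon(1)\dim\sigma=\dim\sigma$. Its image therefore has dimension $\dim\sigma$. It contains $\sigma$ by Frobenius reciprocity, so it is an extension of $\sigma$.

The dimension formula follows from Lemmas \ref{L:torus} and \ref{L:prod} and Proposition \ref{P:rank1}(2), because $z_{\It}=\prod_{\alpha>0}z_\alpha=\prod_{\alpha>0}|n_\alpha|$.

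Put $U_0=U\cap K$ and $U_1^\pm=U^\pm\cap\Gamma(1)$. The groups $U_1^\pm$ are conjugate in $\Kt$, and $\sigma^{U_1^-}\cong\tau$. Hence $\sigma^{U_1^+}=\sigma^{U_0}$. A $\Gammat(1)$-endomorphism of $\sigma$ preserves this space, and is scalar on it by Lemma \ref{L:torus}. This space generates $\sigma$ under $U_1^-$, so $\sigma$ is irreducible on $\Gammat(1)$.

Two extensions thus differ by a character of $G(\kappa)$ that is trivial on $B(\kappa)$. Such a character is trivial.
\end{proof}

\begin{Cor}\label{C:finite}
Let $\tau$ be $\Phi$-spherical. The functor $\pi\mapsto\pi\otimes\sigma$ is an equivalence from representations of $G(\kappa)$ to representations of $\Kt$ that are $\sigma$-isotypic on $\Gammat(1)$. Moreover $\Hcal(\Gt,\Kt;\sigma^\vee)\cong\C[\Yt]^W$.
\end{Cor}

\begin{proof}
By Clifford theory, $\Hom_{\Gammat(1)}(\sigma,-)$ is a quasi-inverse. For the second claim, $\Hcal(\Gt,\Kt;\sigma^\vee)\cong\varepsilon\Hcal\varepsilon\cong\Hcal(G',K')$, and we apply the Satake isomorphism for $G'$.
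\end{proof}

\subsection{Minimal depth}

\begin{proof}[Proof of Theorem \ref{T:depth}]
\emph{Step 1: $\sigma$ has depth at most $c$.}
Let $J=\Gammat_0(c)$, $\alpha>0$, $0\neq s\in\Ocal$ and $t\in\pf^c$. By Lemma \ref{L:Hilb}(2), $u=1+st$ lies in $R_\alpha$, and it is an $n_\alpha$-th power unless $s$ is a unit. So the symbol in \eqref{E:swap} is trivial and $\tau(h_\alpha(u))=1$. Averaging \eqref{E:swap} gives $z_{J^\alpha}=1$.

By Lemma \ref{L:prod}, $\sigma_J$ is then $\tau$, with $J_{\pm\Phi^+}$ acting trivially. Since $\sigma$ contains $\sigma_J$, the space $\sigma^{U_0}$ is fixed by every $x_\beta(\pf^c)$. By Lemma \ref{L:torus}, $\Tt_c$ acts on it by scalars. So $\Gammat(c)$ acts on $\sigma^{U_0}$ by a character $\lambda$.

The group $\Tt_0U_0$ fixes $\lambda$, since it preserves $\sigma^{U_0}$. The $w_\alpha(1)$ fix $\lambda$, since $\tau$ is $W$-invariant. So $\Kt$ fixes $\lambda$, and $\Gammat(c)$ acts on all of $\sigma$ by $\lambda$. If $G$ is simply connected, the $h_\alpha(1+\pf^c)$ and $\mu_n$ generate $\Tt_c$, so $\lambda$ takes values in $\mu_n$.

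\emph{Step 2: lower bounds.}
Suppose that $\Gammat(k)$ acts by a character $\lambda$ on some genuine representation of $\Kt$. Then $\lambda$ is $\Kt$-invariant. So $\Tt_k$ is central in $\Tt_0$, and $k\geq c(m_0)$.

Put $\psi_\beta(t)=\lambda(x_\beta(t))$ for $t\in\pf^k$. For $u=1+st$, formula \eqref{E:swap} gives
\begin{equation}\label{E:conj}
x_\alpha(s)x_{-\alpha}(t)x_\alpha(-s)=(-s,u)_\alpha\,x_{-\alpha}(t/u)\,h_\alpha(u)\,x_\alpha(-s^2t/u).
\end{equation}
We claim:
\begin{equation}\label{E:claim}
\text{if $\psi_{\pm\alpha}$ are trivial on $\pf^{k+1}$, then $k\geq c(n_\alpha)$.}
\end{equation}
Indeed, fix $u\in1+\pf^k$, let $s\in1+\pf$, and put $t=(u-1)/s$. Applying $\lambda$ to \eqref{E:conj} gives
\[
1=(-s,u)_\alpha\,\lambda(h_\alpha(u))\,\psi_\alpha(1-u).
\]
So $(s,u)_\alpha$ does not depend on $s$, and is trivial. Since $\mu_{q-1}\subseteq R_\alpha$, we get $u\in R_\alpha$. The claim follows from Lemma \ref{L:Hilb}(2).

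For $\sigma$ every $\psi_\beta$ is trivial, since each $x_\beta(\pf)$ fixes a nonzero vector. So $\sigma$ has depth exactly $c$.

In general $\psi_\beta$ is trivial on $(b-1)\pf^k$ for every $b\in\beta(T_0)$. If $q>2$ or $\la\beta,Y\ra=\Z$, there is such a $b$ with $v(b-1)\leq1$. Then $\psi_\beta$ is trivial on $\pf^{k+1}$.

Suppose that $q=2$ and $\la\beta,Y\ra=2\Z$, and that $\beta$ is not orthogonal to all the other roots. Then there is a root $\gamma$ with $\la\beta,\gamma^\vee\ra=-2$ and $\la\gamma,\beta^\vee\ra=-1$, and
\[
[x_\gamma(1),x_\beta(t)]=x_{\beta+\gamma}(\pm t)\,x_{\beta+2\gamma}(\pm t).
\]
Here $\la\beta+\gamma,\beta^\vee\ra=1$ and $\beta+2\gamma=s_\gamma\beta$. So $\psi_\beta$ is again trivial on $\pf^{k+1}$.

In the remaining case, $q=2$ and $\beta$ is a root of a direct factor $\SL_2$. If $n_\beta$ is odd or $F=\Q_2$, the required bound is $k\ge1$. Otherwise $b=(1+\varpi)^2$ shows that $\psi_{\pm\beta}$ are trivial on $\pf^{k+2}$. Then \eqref{E:claim}, applied to $\Gammat(k+1)$, gives $k\geq c(n_\beta)-1$. In all cases $k\geq c^\flat$.

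\emph{Step 3: the value $c^\flat$ is attained.}
Write $G=\SL_2^r\times G_1$, where the displayed factors carry the exceptional roots. The preimages of the factors commute, since $\SL_2(F)$ is perfect. The corresponding decomposition of $Y$ is orthogonal for $B_Q$. So Step 1 gives a representation of depth at most $c^\flat$ for $G_1$. Taking tensor products, it suffices to treat $G=\SL_2$ with $\alpha$ exceptional.

If $F=\Q_2$, then $n=2$ and $c^\flat=1$. In the Weil representation for an additive character of conductor $8\Z_2$, the odd functions on $\Z_2/4\Z_2$ form a $\Kt$-stable line. This has depth $1$.

Otherwise $v(2)\geq2$ and $k=c(n_\alpha)-1\geq3$. Let $\Gamma^\flat$ be the kernel of $\sigma$ on $\Gammat(k+2)$. By Step 1 it is normal in $\Kt$, and it is generated by the $x_{\pm\alpha}(t)$ and $h_\alpha(1+t)$ with $t\in\pf^{k+2}$. By \eqref{E:torus}, \eqref{E:swap} and Lemma \ref{L:Hilb},
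\[
\Gammat(k)/\Gamma^\flat\cong\mu_n\times(\pf^k/\pf^{k+2})^3,
\]
with the three factors embedded by $x_\alpha(t)$, $x_{-\alpha}(t)$ and $h_\alpha(1+t)$.

The group $\pf^k/\pf^{k+2}$ is killed by $2$. Choose a character $\psi$ of it that is nontrivial on $\pf^{k+1}$. Let $\lambda$ be the genuine character equal to $\psi$ on each of the three factors. It is fixed by $w_\alpha(1)$, which exchanges $x_\alpha(t)$ with $x_{-\alpha}(-t)$, and $h_\alpha(u)$ with $h_\alpha(u^{-1})$.

Let $0\neq s\in\Ocal$. Modulo $\Gamma^\flat$, the element $x_\alpha(s)$ commutes with the first and third factors, because $(1+\pf^k)^2\subseteq1+\pf^{k+2}$. By \eqref{E:conj}, and since $-1\in1+\pf^2$,
\[
\lambda\big(x_\alpha(s)x_{-\alpha}(t)x_\alpha(-s)\big)=(s,1+st)_\alpha\,\psi((s+s^2)t)\,\psi(t).
\]
This equals $\psi(t)$ by Lemma \ref{L:Hilb}(3). So $\lambda$ is $\Kt$-invariant. On any irreducible constituent of $\Ind_{\Gammat(k)}^{\Kt}\lambda$, the group $\Gammat(k)$ acts by $\lambda$, which takes values in $\mu_n$. Such a constituent has depth at most $k=c^\flat$.
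\end{proof}

\appendix
\section{Hilbert symbols}

\begin{proof}[Proof of Lemma \ref{L:Hilb}]
(1) By local class field theory, the annihilator of $\Ocal^\times$ in $F^\times/F^{\times m}$ consists of the classes whose $m$-th roots generate unramified extensions. These classes are represented by units, and they form the dual of $F^\times/\Ocal^\times F^{\times m}\cong\Z/m$. Now use $[\Ocal^\times:\Ocal^{\times m}]=m|m|^{-1}$ and $(-,-)_m=(-,-)_n^{n/m}$.

(2) The prime-to-$p$ part of the symbol is trivial on $(1+\pf)\times F^\times$. So we may take $m=p^r$ with $r\geq1$. Put $i=c(p)$, so that $c(m)=i+(r-1)v(p)$.

We use two standard facts \cite[Chs.~I, III]{FV}. First, the $p$-th power map sends $1+\pf^j$ into $1+\pf^{j+v(p)}$ for $j\geq v(p)/(p-1)$, and does so bijectively if the inequality is strict. Second, $F(u^{1/p})/F$ is trivial if $v(u-1)>i$, unramified if $v(u-1)=i$ (and nontrivial for some such $u$), and ramified if $v(u-1)=i-1$. Since $(u^{m/p},-)_m=(u,-)_p$, the claim follows.

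(3) Here $m$ is a power of $2$, and $i-1>v(2)$. The same argument reduces us to $m=2$ and $k=i-1$.

If $v(u-1)=k+1$, then $F(\sqrt u)$ is the unramified quadratic extension, because $q=2$. So $(s,u)_2=(-1)^{v(s)}$. If $v(u-1)=k$, then $(\sqrt u-1)/\varpi^{v(2)-1}$ is a uniformizer of $F(\sqrt u)$, and the discriminant is $\pf^2$. So $(-,u)_2$ is trivial on $1+\pf^2$ and equals $-1$ on the other units.

Hence $(s,1+st)_2=-1$ exactly when $v(t)=k$ and either $v(s)=1$ or $v(1+s)=1$. This is the stated condition.
\end{proof}

\end{document}
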